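\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ee}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\title{Selection of small solitary waves for nonlinear Schr\"odinger equations with generic electromagnetic potential in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
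\maketitle

\begin{abstract}
We study small $H^1$ solutions of the cubic Schr\"odinger equation in $\RR^3$ with short-range magnetic and electric potentials $A$ and $V$. For every $A$ and an open dense set of $V$, with no restriction on the number of eigenvalues, each small solution converges to one standing wave plus a scattering wave. The main step is to prove that the nonlinear Fermi golden rule holds at all the required orders for generic $V$. The word ``generic'' cannot be removed: for some smooth radial $V$ and $A=0$, the focusing equation has arbitrarily small solutions which converge to no standing wave.
\end{abstract}

\section{Introduction}

Let $\psi:\RR^3\times\RR\to\CC$ solve
\begin{equation}\label{NLS}
i\pp_t\psi=H\psi+g(\psi),\qquad \psi(0)=\psi_0\in H^1(\RR^3),
\end{equation}
where
\[
H=-\Delta+2iA\cdot\nabla+i(\nabla\cdot A)+V,\qquad g(\psi)=\sigma|\psi|^2\psi,\quad\sigma=\pm1 .
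\]
The magnetic potential $A$ and the electric potential $V$ are real and vanish at infinity. The equation models a self-interacting charged wave in an external field.

A family of small standing waves $e^{-iEt}Q(x)$ bifurcates from each simple eigenvalue of $H$. One expects a small solution to choose one of them and to radiate everything else, so that
\begin{equation}\label{select}
\lim_{t\to\infty}\|\psi(t)-e^{i\gamma(t)}Q-e^{-itH}\eta_+\|_{H^1}=0
\end{equation}
for some $Q\in H^1$, $\gamma(t)\in\RR$ and $\eta_+\in H^1\cap\Ran P_c$. Here $P_c$ projects onto the continuous spectral subspace of $H$.

When $H$ has a single eigenvalue and $A=0$, this goes back to Soffer and Weinstein \cite{SW1} for localized data, and to Gustafson, Nakanishi and Tsai \cite{GNT} in $H^1$. See \cite{Na,MMS} for data of small mass and large energy. Koo \cite{Koo} extended the $H^1$ theorem to magnetic potentials, still with one eigenvalue.

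With several eigenvalues, the discrete modes have to lose energy by resonating with the continuous spectrum. The condition that they do so is the nonlinear Fermi golden rule of Sigal \cite{Si}. For $A=0$, two eigenvalues were treated in \cite{TY,SW2}. Cuccagna and Maeda \cite{CM1,CM2,CM3} proved \eqref{select} for $A=0$, Schwartz $V$ and any number of rationally independent eigenvalues. These works take the Fermi golden rule as a hypothesis. Conditions of this type are expected to be generic; see for example \cite{GS}. In \cite{CM2} the rule is obtained by varying the higher Taylor coefficients of the nonlinearity, assuming another nonvanishing condition on $H$. For the cubic equation that freedom is absent, and to our knowledge genericity in the potential was known at most in low order.

In this paper we prove \eqref{select} for every $A$ and generic $V$. We also show that it is false for some $V$.

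Write $(f,h)=\int\bar fh$, $\la f,h\ra=\Re(f,h)$ and $R(\zeta)=(H-\zeta)^{-1}$. The spaces $L^p_s$ and $H^k_s$ carry the weight $\la x\ra^s$. Fix $b>0$, put $\nu=1+b/2$, and let $\VV$ be the Banach space of real $V$ with $\la x\ra^{2+b}V\in L^\infty$.

\begin{assumption}\label{a1} (Decay assumption)
$V\in\VV$. The field $A$ is continuous, $|A|\lesssim\la x\ra^{-1-b}$, $\nabla\cdot A\in L^\infty$, and $\la x\ra^{1+b'}A\in\dot W^{1/2,6}$ for all small $b'>0$.
\end{assumption}

These are the hypotheses of \cite{EGS}, together with the bound on $\nabla\cdot A$ that is also used in \cite[Appendix B]{Koo}. The operator $H$ is self-adjoint on $H^2$. We call zero \emph{regular} if $Hf=0$ has no nonzero solution in $\dot H^1$. This is the usual requirement that zero be neither an eigenvalue nor a resonance. Indeed, a solution in $\bigcap_{s>1/2}L^2_{-s}$ lies in $\dot H^1$ by Caccioppoli's inequality on dyadic shells, and the converse follows by iterating $f=\Delta^{-1}(H+\Delta)f$.

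Suppose the negative eigenvalues $e_1<\dots<e_N$ are simple, with normalized eigenfunctions $\phi_j$. We use the index sets of \cite{CM2}. Let $\delta_j$ be the standard basis of $\ZZ^N$, and let $\II=\{n\in\ZZ^N:\sum n_j=1\}$. Put $|n|=(|n_1|,\dots,|n_N|)$ and $\|n\|=\sum|n_j|$. Write $n'\prec n$ if $|n'|\le|n|$ componentwise and $|n'|\ne|n|$. Call $n\in\II$ \emph{resonant} if $n\cdot e>0$, and set
\begin{gather*}
\KK=\{n\in\II:\text{ no }n'\prec n\text{ is resonant}\},\\
\MM=\{m\in\KK:m\cdot e>0\},\qquad\NN=\KK\setminus\MM .
\end{gather*}
Choose an integer $M\ge1$ with $M(e_k-e_j)>|e_1|$ for all $j<k$. Then $(M+1)\delta_k-M\delta_j$ is resonant. So an element of $\KK$ has at most one entry of modulus greater than $M$, and $\|n\|\le2NM$ on $\KK$.

For $z\in\CC^N$ let $z^n=\prod z_j^{n_j}$, where $z_j^{-k}$ means $\bar z_j^k$, and let $Z(z)=\sum_{m\in\MM}|z^m|$. Every $n\in\II\setminus\KK$ has some $m\in\MM$ with $m\prec n$, and $\|n\|-\|m\|$ is even. Hence
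\begin{equation}\label{ideal}
|z^n|\le|z|^2Z(z)\qquad(n\in\II\setminus\KK,\ |z|\le1).
\end{equation}

\begin{assumption}\label{a2} (Spectral assumption)
Zero is regular, the negative eigenvalues are simple, and the numbers $n\cdot e$, $n\in\KK$, are nonzero and distinct.
\end{assumption}

Set $\phi_{\delta_j}=\phi_j$. For $n\in\KK$ with $\|n\|\ge3$, define recursively
\begin{equation}\label{rec}
G_n=\sigma\sum\phi_{n'}\overline{\phi_{n''}}\phi_{n'''},\qquad\text{and}\qquad\phi_n=-R(n\cdot e)G_n\quad\text{if }n\in\NN .
\end{equation}
The sum is over triples in $\II$ with $n'-n''+n'''=n$ and $|n'|+|n''|+|n'''|=|n|$. Such triples lie in $\NN$.

\begin{assumption}\label{a3} (Fermi golden rule)
For every $m\in\MM$,
\[
\Gamma_m:=\Im\big(G_m,R(m\cdot e+i0)G_m\big)>0 .
\]
\end{assumption}

Let $\Sigma=\{f:e^{a\la x\ra}f\in H^2\}$ with $a>0$ small, and let $D$ denote the real derivative in $z$. The next lemma is the magnetic version of the refined profile of \cite{CM2}.

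\begin{lemma}\label{profile} (Nonlinear bound states and refined profile)
Under Assumptions \ref{a1} and \ref{a2} there are smooth functions $\omega(s)\in\RR^N$ and $\Phi_n(s)\in\Sigma$, $n\in\NN$, of small $s=(|z_1|^2,\dots,|z_N|^2)$, with $\omega(0)=e$ and $\Phi_n(0)=\phi_n$, such that
\[
\Phi(z)=\sum_{n\in\NN}z^n\Phi_n(s),\qquad Y_0(z)=(-i\omega_j(s)z_j)_{j\le N}
\]
satisfy
\begin{equation}\label{S0}
S_0:=H\Phi+g(\Phi)-iD\Phi\,Y_0=\sum_{n\in\II\setminus\NN}z^ng_n(s).
\end{equation}
The sum is finite, the $g_n$ are smooth with values in $\Sigma$, and $g_m(0)=G_m$ for $m\in\MM$. In particular $Q_j[z_j]=\Phi(z_j\delta_j)$ solves $HQ+g(Q)=\omega_jQ$.
\end{lemma}

We measure the radiation on $t\ge0$ in the norm
\[
\|\eta\|_X=\|\eta\|_{L^2_tH^1_{-\nu}}+\|\eta\|_{L^{8/3}_tW^{1,4}}+\|\eta\|_{L^\infty_tH^1}.
\]

\begin{theorem}\label{t1} (Generic selection of small solitary waves)
Fix any $A$ as in Assumption \ref{a1}, and let $\mathcal G_A$ be the set of $V\in\VV$ satisfying Assumptions \ref{a2} and \ref{a3}.

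(i) $\mathcal G_A$ is open and dense in $\VV$. In fact, any $V\in\VV$ can be moved into $\mathcal G_A$ by adding a $C_c^\infty$ function which is arbitrarily small in the Schwartz topology.

(ii) Let $V\in\mathcal G_A$ and $\sigma=\pm1$. If $\ee=\|\psi_0\|_{H^1}$ is small enough, the solution of \eqref{NLS} is global and has a unique decomposition $\psi=\Phi(z)+\eta$ with $z$ small and $i\eta\perp\Ran D\Phi(z)$ for $\la\cdot,\cdot\ra$. It satisfies
\[
\|\eta\|_X+\|Z(z)\|_{L^2_t}\lesssim\ee ,
\]
and \eqref{select} holds with $Q=Q_j[\rho]$ for some $j$ and $0\le\rho\lesssim\ee$. (If $N=0$, then $\Phi=Q=0$.)

(iii) The ground states are asymptotically stable. There is $c>0$ such that, if in addition $\|\psi_0-(\phi_1,\psi_0)\phi_1\|_{H^1}\le c\ee$, then $j=1$ and $\rho\sim\ee$.
\end{theorem}

\begin{remark}
If $N=1$, then $\MM$ is empty and the assumptions only ask that zero be regular. Part (ii) is then the theorem of \cite{Koo}. The $L^1_t$ bound on $\dot z+iEz$ stated there follows from \eqref{mod} below, since $S=0$.
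\end{remark}

It is natural to ask whether \eqref{select} holds for all potentials. It does not.

\begin{theorem}\label{t2} (Failure of selection)
Let $A=0$ and $\sigma=-1$. Let $V\in C_c^\infty$ be radial, with zero regular. Suppose that the odd eigenfunctions of $H$ are exactly the linear combinations of $x_kf(|x|)$, $k=1,2,3$, for one real function $f$. Then there are global solutions of \eqref{NLS} with arbitrarily small $\|\psi_0\|_{H^1}$ for which \eqref{select} fails for every choice of $Q$, $\gamma$ and $\eta_+$.
\end{theorem}

An example is $V=-\kappa V_0$, where $0\le V_0\in C_c^\infty$ is radial and $\kappa$ is slightly above the first value at which angular momentum one has a bound state. The solutions stay near a dipole-shaped excited state, of the kind studied in \cite{GP}, but the direction of the dipole has no limit. Theorem \ref{t2} does not rule out the weaker statement that the localized part of a small solution always approaches the \emph{set} of standing waves. We leave that question open, as well as the defocusing analogue of Theorem \ref{t2}.

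Our proof of Theorem \ref{t1}(ii) follows the strategy of \cite{CM2,CM3}. Since $A$ decays slowly, we replace dispersive decay estimates by Plancherel's theorem in time. The main new point is (i). We add to $V$ a very narrow well and increase its depth until it almost binds. In this regime, familiar from the theory of point interactions \cite{AGHH}, all the resolvents in \eqref{rec} have the same rank-one leading part. The terms of $G_m$ then cannot cancel. Analyticity in the depth transfers the conclusion to arbitrarily shallow wells.

Section \ref{sLin} collects the linear estimates. Section \ref{sDyn} proves parts (ii) and (iii) of Theorem \ref{t1}, and Section \ref{sGen} proves part (i). Theorem \ref{t2} is proved in Section \ref{sEx}. The appendices contain the proofs of Lemmas \ref{profile}, \ref{equiv} and \ref{indep}.

\section{Linear estimates}\label{sLin}

We use the following known results. Under Assumption \ref{a1}, $H$ has essential spectrum $[0,\infty)$ and no positive eigenvalue. The limits $R(\lambda\pm i0):L^2_\nu\to L^2_{-\nu}$ exist in norm and are continuous in $\lambda>0$ \cite{Ag,IS,KoT}. If zero is regular, then by \cite[Theorems 1.1 and 1.2]{EGS}
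\begin{equation}\label{EGS}
\sup_{\Im\zeta>0}\|R(\zeta)P_c\|_{L^2_\nu\to L^2_{-\nu}}<\infty,\qquad\|e^{-itH}P_cf\|_{L^{8/3}_tL^4}\lesssim\|f\|_2 .
\end{equation}

Off the spectrum, $R(\zeta)$ maps $L^2_s$ to $H^2_s$ for all $s$, and $e^{-a\la x\ra}L^2$ to $\Sigma$ for small $a$, locally uniformly in $\zeta$. This is seen by conjugating $H$ with a slowly varying weight. Contour integration gives the same bounds for eigenprojections and reduced resolvents. Finally, the coefficients of $H$ are bounded, so unique continuation holds: a nonzero $H^2_{\rm loc}$ solution of $(H-\lambda)f=0$ cannot vanish on an open set.

The next two lemmas are versions of the linear estimates in \cite{Koo}.

\begin{lemma}\label{equiv} (Equivalent norms)
Let $E=L^p$ with $1<p<\infty$, or $E=L^2_s$. For large $K$,
\[
\|(H+K)^{1/2}f\|_E\sim\|f\|_E+\|\nabla f\|_E .
\]
\end{lemma}

\begin{lemma}\label{str} (Mixed Strichartz and weighted estimates)
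Let zero be regular, and put $X'=L^2_tH^1_\nu+L^{8/5}_tW^{1,4/3}$. If $i\pp_t\xi=H\xi+P_cF$ and $\xi(0)\in\Ran P_c$, then on any interval $[0,T]$
\[
\|\xi\|_X\lesssim\|\xi(0)\|_{H^1}+\|F\|_{X'} .
\]
If $F\in X'$ on $[0,\infty)$, then $e^{itH}\xi(t)$ converges in $H^1$.
\end{lemma}

\begin{proof}
By Lemma \ref{equiv} it suffices to prove the estimates with one derivative less. The resolvent bound in \eqref{EGS} gives the homogeneous $L^2_tL^2_{-\nu}$ estimate by Kato's theorem. By Plancherel in $t$, it also gives the retarded estimate from $L^2_tL^2_\nu$ to $L^2_tL^2_{-\nu}$. In every other pairing the time exponent of the source is smaller than that of the target. Those retarded estimates follow from the homogeneous ones, their duals and the Christ--Kiselev lemma \cite{CK}. The dual estimates also show that $e^{itH}\xi(t)$ is Cauchy.
\end{proof}

The usual contraction argument now gives local well-posedness in $C_tH^1\cap L^{8/3}_tW^{1,4}$. The mass $\|\psi\|_2^2$ and the energy
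\[
\EE(\psi)=\tfrac12\la H\psi,\psi\ra+\tfrac\sigma4\|\psi\|_4^4
\]
are conserved. Hence small solutions are global, with $\|\psi(t)\|_{H^1}\lesssim\|\psi_0\|_{H^1}$. We write $\EE'(\psi)=H\psi+g(\psi)$.

\section{Proof of the main theorem: dynamics}\label{sDyn}

We derive the modulation equations for a general profile, because they are needed again in Section \ref{sEx}. Let $\phi_1,\dots,\phi_N$ be an orthonormal basis of eigenfunctions for the point spectrum of $H$, either on $L^2$ or on a symmetry class preserved by \eqref{NLS}. Suppose that $\Phi$ and $\EE'(\Phi)$ are smooth maps from a neighbourhood of $0\in\CC^N$ to $\Sigma$, and that $\Phi(z)=\sum z_j\phi_j+O(|z|^3)$.

The form $\la iD\Phi\,v,D\Phi\,v'\ra$ on $\CC^N$ is nondegenerate for small $z$. So there are unique $Y(z)\in\CC^N$ and $S(z)\in\Sigma$ with
\begin{equation}\label{YS}
\EE'(\Phi)=iD\Phi\,Y+S,\qquad\la S,D\Phi\,v\ra=0\quad\text{for all }v .
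\end{equation}
They are smooth, with $Y=O(|z|)$ and $S=O(|z|^3)$. We expand $g(\Phi+\eta)-g(\Phi)=F_1+F_2+F_3$, where
\[
F_1=\sigma(2|\Phi|^2\eta+\Phi^2\bar\eta),\qquad F_2=\sigma(2\Phi|\eta|^2+\bar\Phi\eta^2),\qquad F_3=\sigma|\eta|^2\eta .
\]

\begin{lemma}\label{modul} (Decomposition and modulation equations)
A solution with $\|\psi_0\|_{H^1}\lesssim\ee$ small decomposes uniquely as $\psi=\Phi(z)+\eta$, with $\la i\eta,D\Phi\,v\ra=0$ for all $v$ and $|z|+\|\eta\|_{H^1}\lesssim\ee$. The parameter $z$ is $C^1$ in $t$, and is a weakly continuous function of $\psi$. With $\xi=P_c\eta$ and $w=\|\eta\|_{L^6_{-\nu}}$, we have
\begin{gather}
\|\eta-\xi\|_\Sigma\lesssim\ee^2\|e^{-a\la x\ra}\xi\|_2,\qquad|\dot z-Y|\lesssim\ee^2w,\label{small}\\
i\pp_t\xi=H\xi+P_c(S+F),\qquad F=F_1+F_2+F_3-iD\Phi(\dot z-Y),\label{xi}
\end{gather}
and, for all $v\in\CC^N$,
\begin{equation}\label{mod}
\la iD\Phi(\dot z-Y),D\Phi\,v\ra=\la i\eta,D^2\Phi(\dot z-Y,v)\ra+\la\eta,DS\,v\ra+\la F_2+F_3,D\Phi\,v\ra .
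\end{equation}
\end{lemma}

\begin{proof}
The implicit function theorem gives $z$ as a smooth function of small $\psi\in H^{-1}$. The orthogonality conditions pass to weak limits, so uniqueness gives weak continuity. They also give $|(\phi_j,\eta)|\lesssim|z|^2\|e^{-a\la x\ra}\eta\|_2$, which implies the first bound in \eqref{small}.

Substitution in \eqref{NLS} gives $i\pp_t\eta=H\eta+S+F$, hence \eqref{xi}. Pair the equation for $\eta$ with $D\Phi\,v$. Differentiating the orthogonality conditions in $t$ gives
\[
\la i\pp_t\eta,D\Phi\,v\ra=-\la i\eta,D^2\Phi(\dot z,v)\ra .
\]
The map $\eta\mapsto H\eta+F_1$ is the Hessian of $\EE$ at $\Phi$, so it is symmetric. Differentiating \eqref{YS} in the direction $v$ therefore gives
\[
\la H\eta+F_1,D\Phi\,v\ra=\la\eta,DS\,v\ra-\la i\eta,D^2\Phi(Y,v)\ra .
\]
These two identities yield \eqref{mod}. Since $DS=O(\ee^2)$, $D^2\Phi=O(\ee)$ and $|\la F_2+F_3,D\Phi\,v\ra|\lesssim\ee w^2|v|$, the second bound in \eqref{small} follows.
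\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(ii) and (iii)]
Take $\Phi$ from Lemma \ref{profile}, and put $\lambda_m=m\cdot e$.

\emph{Step 1: the source.} Let $\Pi(z)$ be the real-linear projection along $i\Ran D\Phi$ onto $(\Ran D\Phi)^\perp$. Then $\Pi=P_c+O(|z|^2)$ and $D\Pi=O(|z|)$. Also $S=\Pi S_0$ and $Y-Y_0=O(\|S_0\|_\Sigma)=O(Z)$. Along $Y_0$ the vector $s$ is constant, and $z^n$ has derivative $-i(n\cdot\omega)z^n$. So \eqref{S0} and \eqref{ideal} give, in $\Sigma$,
\begin{equation}\label{Sexp}
\begin{aligned}
S&=\sum_{m\in\MM}z^mP_cG_m+O(\ee^2Z),\\
DS\,Y&=-i\sum_{m\in\MM}\lambda_mz^mP_cG_m+O(\ee^2Z).
\end{aligned}
\end{equation}
Since $\|m\|\ge3$ for $m\in\MM$, we also have
\begin{equation}\label{osc}
(\pp_t+i\lambda_m)z^m=O(\ee^2(Z+w)).
\end{equation}
By \eqref{YS},
\[
\frac d{dt}\EE(\Phi)=\la iD\Phi\,Y,D\Phi\,\dot z\ra=-\la iD\Phi(\dot z-Y),D\Phi\,Y\ra .
\]
Taking $v=Y$ in \eqref{mod}, we obtain
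\begin{equation}\label{energy}
\frac d{dt}\EE(\Phi)=\Big\la\xi,\ i\sum_{m\in\MM}\lambda_mz^mG_m\Big\ra+O(\ee^2w(w+Z)).
\end{equation}

\emph{Step 2: the radiation.} Work on $[0,T]$ under the bootstrap hypothesis $\|\eta\|_X\le C_0\ee$. We take $\ee$ small in terms of $C_0$, and implicit constants will not depend on $C_0$ or $T$. The terms $F_1$ and $D\Phi(\dot z-Y)$ are $O(\ee^2\|\eta\|_X)$ in $L^2_tH^1_\nu$. By H\"older,
\[
\|F_2+F_3\|_{L^{8/5}_tW^{1,4/3}}\lesssim\big(\ee\|\eta\|_{L^4_tL^4}+\|\eta\|_{L^8_tL^4}^2\big)\|\eta\|_{L^{8/3}_tW^{1,4}} .
\]
The $X$ norm controls $L^q_tL^4$ for all $q\ge8/3$. Hence $\|F\|_{X'}\lesssim\ee$.

Put $\mathcal Z=\|Z\|_{L^2(0,T)}$ and $f_m=1_{[0,T]}z^m$, and define
\[
\xi_1(t)=-i\int_0^te^{-i(t-t')H}P_c\sum_mf_m(t')G_m\,dt' .
\]
Lemma \ref{str}, \eqref{small} and \eqref{Sexp} give
\begin{equation}\label{rad}
\|\xi-\xi_1\|_X\lesssim\ee+\ee^2\mathcal Z,\qquad\|\eta\|_X\lesssim\ee+\mathcal Z .
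\end{equation}
Integrate \eqref{energy}, and use $|\EE(\Phi)|\lesssim\ee^2$. This gives
\begin{equation}\label{Lam}
\Lambda:=-\int_0^T\Big\la\xi_1,\ i\sum_m\lambda_mf_mG_m\Big\ra dt=O(\ee^2+\ee\mathcal Z+\ee^2\mathcal Z^2).
\end{equation}

\emph{Step 3: damping.} Let $\hat f(\tau)=\int e^{i\tau t}f\,dt$. Then $\hat\xi_1=-R(\tau+i0)P_c\sum\hat f_mG_m$. By Plancherel, $2\pi\Lambda$ is a sum over pairs $(m,m')$. The diagonal terms are
\[
\lambda_m\int|\hat f_m(\tau)|^2\,\Im\big(G_m,R(\tau+i0)P_cG_m\big)\,d\tau .
\]
By \eqref{EGS}, the other terms are $O(\int|\hat f_m\hat f_{m'}|)$ with $m\ne m'$.

The imaginary part above is nonnegative. By continuity it is at least $\Gamma_m/2$ on a fixed interval $I_m$ centred at $\lambda_m$, and we can take these intervals disjoint. By \eqref{osc}, $(\tau-\lambda_m)\hat f_m$ is the sum of a function of $L^2$ norm $O(\ee^2\mathcal Z+\ee)$ and two boundary terms of size $O(\ee^3)$. Thus
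\[
\|\hat f_m\|_{L^2(\RR\setminus I_m)}\lesssim\ee^2\mathcal Z+\ee .
\]
It follows that $\Lambda\ge c\mathcal Z^2-C(\ee^2+\ee\mathcal Z+\ee^2\mathcal Z^2)$. With \eqref{Lam} we get $\mathcal Z\lesssim\ee$, and then $\|\eta\|_X\lesssim\ee$ by \eqref{rad}. For large $C_0$ this closes the bootstrap, so both bounds hold on $[0,\infty)$.

\emph{Step 4: selection.} We now know that $S+F\in X'$. Hence $e^{itH}\xi(t)\to\eta_+$ in $H^1$. In particular $\xi(t)\rightharpoonup0$, so \eqref{small} gives $\|\eta(t)-e^{-itH}\eta_+\|_{H^1}\to0$.

The function $Z(z(t))$ is Lipschitz and square integrable, so it tends to zero. For $j<k$ we have $|z_j|^M|z_k|^{M+1}\le Z$, so $z_jz_k\to0$. By conservation of mass, $\|\Phi(z(t))\|_2$ converges. The limit set of $z(t)$ is therefore connected, and lies both in the union of the coordinate axes and in a level set of $\|\Phi\|_2$. Since $\|Q_j[\rho]\|_2$ is strictly increasing in small $\rho\ge0$, the limit set lies in one circle $\{e^{i\gamma}\rho\delta_j:\gamma\in\RR\}$. This proves (ii).

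For (iii), the conserved quantity $2\EE-e_1\|\psi\|_2^2$ equals $\la(H-e_1)\psi,\psi\ra+O(\ee^4)$. This quadratic form is comparable to $\|\psi-(\phi_1,\psi)\phi_1\|_{H^1}^2$. So the latter norm stays $O(c\ee+\ee^2)$. For small $c$, conservation of mass gives $|z_1(t)|\sim\ee$ for all $t$.
\end{proof}

\section{Proof of the main theorem: genericity}\label{sGen}

Throughout this section $A$ is fixed, and all perturbations of $V$ are real.

\begin{lemma}\label{indep} (Independence of densities)
Let $\phi_1,\dots,\phi_N$ be eigenfunctions of $H$ for distinct negative eigenvalues. Then $|\phi_1|^2,\dots,|\phi_N|^2$ are linearly independent.
\end{lemma}

\begin{lemma}\label{spec} (Genericity of the spectral assumption)
Assumption \ref{a2} defines an open subset of $\VV$, which can be reached from any $V$ by arbitrarily small $C_c^\infty$ perturbations. On this set $N$, $\NN$ and $\MM$ are locally constant, and each $\Gamma_m$ is continuous.
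\end{lemma}

\begin{proof}
By Hardy's inequality and the decay of $A$ and $V$, the quadratic form of $H$ on $\dot H^1$ is represented by $1+C_V$. Here $C_V$ is compact, self-adjoint and continuous in $V$. Zero is regular exactly when $1+C_V$ is invertible, and $N$ is the negative index of $1+C_V$. So regularity is an open condition, and $N$ is finite and locally constant where it holds.

Let $\chi\ge0$ be a cutoff to a large ball. Then $\int\chi|f|^2$ is positive definite on $\ker(1+C_V)$. Hence zero is regular for $V+t\chi$ when $t\ne0$ is small.

If $\phi,\phi'$ are orthonormal eigenfunctions with the same eigenvalue, unique continuation gives $\chi\in C_c^\infty$ with $(\phi,\chi\phi')\ne0$. This perturbation splits the eigenvalue to first order. After finitely many such steps all eigenvalues are simple.

For $\mu\in\ZZ^N\setminus\{0\}$, the derivative of $\mu\cdot e$ in the direction $\chi$ is $\int\chi\sum\mu_j|\phi_j|^2$. By Lemma \ref{indep} it is nonzero for some $\chi$. Since $M$ can be chosen locally constant, we can arrange that $\mu\cdot e\ne0$ whenever $0<\|\mu\|\le4NM$. This implies Assumption \ref{a2}.

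Under that assumption, the signs of $n\cdot e$ for $n\in\KK$ persist under small perturbations. Any $n'\prec n\in\KK$ lies in $\NN$, and any $n\notin\KK$ lies above an element of $\MM$. So $\NN$ and $\MM$ persist, and so does the assumption. With a continuous choice of the $\phi_j$, the $G_m$ are continuous in $L^2_\nu$. Changing the normalization of the $\phi_j$ only multiplies $G_m$ by a nonzero constant. Finally, multiplication by $V\in\VV$ maps $L^2_{-\nu}$ to $L^2_\nu$, so a Neumann series shows that $R(\lambda+i0)$ is jointly continuous in $(V,\lambda)$.
\end{proof}

It remains to take $V$ satisfying Assumption \ref{a2} and one $m\in\MM$, and to make $\Gamma_m$ positive by a small perturbation. The finitely many $m$ can then be treated in turn.

Put $\lambda=m\cdot e$ and $\mathcal J=R(\lambda+i0)-R(\lambda-i0)$. If primes refer to $H'=H-W$ with $W\in C_c^\infty$, the resolvent identity gives
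\begin{equation}\label{jump}
\mathcal J'=\big(1+R'(\lambda+i0)W\big)\,\mathcal J\,\big(1+WR'(\lambda-i0)\big).
\end{equation}
By symmetry between $H$ and $H'$, the set of $\lambda>0$ where $\mathcal J=0$ does not depend on $W$. It has empty interior, by Stone's formula. Since $\sum m_j=1$, we can fix $\chi\in C_c^\infty$ with
\begin{equation}\label{chi}
\sum_jm_j\int\chi|\phi_j|^2>0 .
\end{equation}
After adding a small multiple of $\chi$ to $V$, we may thus assume that $u=\mathcal Jf_0\ne0$ for some $f_0\in L^2_\nu$. The functions $u$ and $\phi_j$ are continuous. By unique continuation there is a point $y$ at which none of them vanishes.

Fix $0\le U\in C_c^\infty$, normalized so that the compact positive operator $K_0=U(-\Delta)^{-1}U$ has norm one. By the Perron--Frobenius theorem, its eigenvalue $1$ is simple, with a normalized eigenfunction $v\ge0$. Define
\[
W_h(x)=h^{-2}U^2\Big(\frac{x-y}h\Big),\qquad H_{s,t}=H+s\chi-tW_h,\qquad R_{s,t}(\zeta)=(H_{s,t}-\zeta)^{-1}.
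\]
In this section $s$ and $t$ are real coupling constants.

Let $\mathcal C$ be the union of small circles around the $e_j$ and small closed discs around the points $n\cdot e$, for $n\in\NN$ with $\|n\|\ge3$. For a small $s_0>0$, it avoids the spectrum of $H_{s,0}$ when $|s|\le s_0$. Below, the upper sign in $\pm$ refers to $\zeta\in\mathcal C$ and the lower sign to $\zeta=\lambda+i0$.

\begin{lemma}\label{well} (A narrow well which almost binds)
Put $d=h^{7/8}$, $\alpha=h^{-1/8}$, $\beta=h^{-3/8}$ and $c=(v,U)>0$. There are real functions $p_h$, bounded in $L^4_\nu$ and with $\int p_h^4\to\varkappa>0$, such that the following hold as $h\to0$, uniformly in $|s|\le s_0$ and $\zeta$.

(a) If $0\le t\le1-d$ and $\zeta\in\mathcal C$, then $R_{s,t}(\zeta)$ exists and
\[
\|R_{s,t}(\zeta)-R_{s,0}(\zeta)\|_{L^2\to L^2}\lesssim h^{1/8}.
\]

(b) If $t=1-d$, $\zeta\in\mathcal C\cup\{\lambda+i0\}$ and $f$ is bounded in $H^2_{-\nu}$, then
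\[
tR_{s,t}(\zeta)W_hf=\alpha\big(cf(y)p_h+o(1)\big)\quad\text{in }L^4_{\pm\nu}.
\]

(c) If $t=1-d$ and $\zeta\in\mathcal C$, then
\[
R_{s,t}(\zeta)=\beta\big(p_h\,(p_h,\cdot)+o(1)\big)\quad\text{in the norm of }L^{4/3}_\nu\to L^4_\nu .
\]
\end{lemma}

\begin{proof}
Let $Bf(x)=h^{1/2}U(x)f(y+hx)$, so that $W_h=B^*B$. Abbreviate $R=R_{s,0}(\zeta)$ and $K=BRB^*$. Whenever $1-tK$ is invertible,
\begin{equation}\label{BS}
R_{s,t}=R+tRB^*(1-tK)^{-1}BR,\qquad R_{s,t}W_h=RB^*(1-tK)^{-1}B .
\end{equation}
We compare $R$ with $R_*=(1-\Delta)^{-1}$. Fix $\theta=29/20$.

By elliptic regularity, duality and interpolation, $R$ maps $H^{r-2}_\nu$ to $H^r_{\pm\nu}$ for $0\le r\le2$. The first-order operator $L=H_{s,0}-\zeta+\Delta-1$ maps $H^r_{\pm\nu}$ to $H^{r-1}_{\pm\nu}$ for $0\le r\le1$, because $A$ and $\nabla\cdot A$ are bounded. Hence
\[
R-R_*=-R_*LR:\quad H^{-\theta}_\nu\to H^{3-\theta}_{\pm\nu}\subset H^\theta_{\pm\nu}\subset L^4_{\pm\nu}.
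\]
Since $\theta<3/2$, scaling gives $\|B^*\|_{L^2\to H^{-\theta}_\nu}\lesssim h^{\theta-1}=h^{9/20}$. We also have the exact formula
\[
(R_*B^*f)(y+hx)=h^{-1/2}\big[(h^2-\Delta)^{-1}Uf\big](x).
\]
Thus $BR_*B^*=K_0+O(h)$. The operators $T_h=h^{-1/4}R_*B^*$ are uniformly bounded from $L^2$ to $L^4_\nu$. The functions $p_h=T_hv$ satisfy $\|p_h\|_4\to\|(-\Delta)^{-1}Uv\|_4>0$. Combining these facts,
\begin{equation}\label{KT}
K=K_0+O(h^{9/10}),\qquad RB^*=h^{1/4}(T_h+o(1)):L^2\to L^4_{\pm\nu}.
\end{equation}
For $\zeta\in\mathcal C$, duality gives $BR=h^{1/4}(T_h^*+o(1)):L^{4/3}_\nu\to L^2$.

For $0\le t\le1-d$ we have $\|(1-tK_0)^{-1}\|\le1/d$. Since $h^{9/10}=o(d)$, it follows that $\|(1-tK)^{-1}\|\le2/d$. At $t=1-d$, the spectral gap of $K_0$ gives
\begin{equation}\label{pole}
(1-tK)^{-1}=d^{-1}\big(v\,(v,\cdot)+o(1)\big).
\end{equation}

For $\zeta\in\mathcal C$, the operators $BR$ and $RB^*$ are $O(h^{1/2})$ on $L^2$, because $H^2\subset L^\infty$. So \eqref{BS} gives (a), as $h/d=h^{1/8}$.

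Functions in $H^2_{\rm loc}$ are H\"older continuous, so $Bf=h^{1/2}(f(y)U+o(1))$ in $L^2$. Now \eqref{BS}--\eqref{pole} give (b), as $h^{3/4}/d=\alpha$. They also give (c), since $h^{1/2}/d=\beta\to\infty$ and $R$ is bounded from $L^{4/3}_\nu\subset H^{-3/4}_\nu$ to $L^4_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(i)]
\emph{Step 1: an analytic path at fixed energy.} By Lemma \ref{well}(a), for small $h$ and $0\le t\le1-d$, the $j$th circle encloses exactly one eigenvalue $e_j(s,t)$ of $H_{s,t}$. It is simple. This eigenvalue and its projection $P_j(s,t)$ are real analytic in $(s,t)$, and differ by $O(h^{1/8})$ from their values at $(s,0)$.

Decrease $s_0$ if necessary. By \eqref{chi}, $\pp_s(m\cdot e(s,t))$ is bounded below by a positive constant. So there is a real analytic function $s(t)=O(h^{1/8})$ with $s(0)=0$ and
\[
m\cdot e(s(t),t)=\lambda\qquad(0\le t\le1-d).
\]

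Put $\phi_j^s=P_j(s,0)\phi_j$ and $\phi_j(t)=P_j(s(t),t)\phi_j^{s(t)}$. Define $\phi_n(t)$ and $G_m(t)$ from these eigenfunctions by \eqref{rec} for $H_{s(t),t}$, keeping the original index sets. The energies $n\cdot e(s(t),t)$ stay in the discs of $\mathcal C$. By Neumann series in weighted spaces,
\[
\Gamma(t)=\Im\big(G_m(t),R_{s(t),t}(\lambda+i0)G_m(t)\big)\ge0
\]
is real analytic on $[0,1-d]$. Only the fixed energy $\lambda$ occurs here, so no analyticity of the resolvent in the energy is needed.

\emph{Step 2: the end of the path.} Let $t=1-d$, $s=s(t)$ and $h\to0$. We have
\[
(R_{s,t}-R_{s,0})(\zeta)\phi_j^s=(e_j(s,0)-\zeta)^{-1}\,tR_{s,t}(\zeta)W_h\phi_j^s .
\]
Integrate this over the $j$th circle and use Lemma \ref{well}(b). Since $\alpha\to\infty$,
\[
\phi_j(t)=\alpha(\kappa_jp_h+o(1))\quad\text{in }L^4_\nu,\qquad\kappa_j=c\phi_j(y)\ne0 .
\]

Define $c_{\delta_j}=1$ and $c_n=\varkappa\sum c_{n'}c_{n''}c_{n'''}$, with the sum as in \eqref{rec}. This sum is not empty: if $n_j>0>n_l$, it contains the triple $(\delta_j,\delta_l,n-\delta_j+\delta_l)$. Hence every $c_n$ is positive. Each triple in the sum satisfies $\kappa^{n'}\overline{\kappa^{n''}}\kappa^{n'''}=\kappa^n$. For $\|n\|=2k+1\ge3$, induction using H\"older's inequality and Lemma \ref{well}(c) gives
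\begin{align*}
G_n(t)&=-(-\sigma)^k\alpha^{2k+1}\beta^{k-1}\big(\varkappa^{-1}c_n\kappa^np_h^3+o(1)\big)&&\text{in }L^{4/3}_\nu,\\
\phi_n(t)&=(-\sigma)^k\alpha^{2k+1}\beta^k\big(c_n\kappa^np_h+o(1)\big)&&\text{in }L^4_\nu\quad(n\in\NN).
\end{align*}

Let $\mathcal J_s$ be the jump of the resolvent of $H_{s,0}$ at $\lambda$. Then $\mathcal J_sf_0\to u$ in $H^2_{-\nu}$. By Lemma \ref{well}(b),
\[
u_h:=\big(1+tR_{s,t}(\lambda+i0)W_h\big)\mathcal J_sf_0=\alpha\big(cu(y)p_h+o(1)\big)\quad\text{in }L^4_{-\nu}.
\]
With $\|m\|=2k+1$, we conclude that
\begin{equation}\label{nonzero}
(u_h,G_m(t))=\pm\alpha^{2k+2}\beta^{k-1}\big(c\,\overline{u(y)}\,c_m\kappa^m+o(1)\big)\ne0
\end{equation}
for small $h$.

Put $\tilde G=(1+tW_hR_{s,t}(\lambda-i0))G_m(t)$. By \eqref{jump}, $\Gamma(t)=(\tilde G,\mathcal J_s\tilde G)/2i$. The form $\mathcal J_s/2i$ is nonnegative. So $\Gamma(t)=0$ would imply $(u_h,G_m(t))=(\mathcal J_sf_0,\tilde G)=0$, contradicting \eqref{nonzero}. Hence $\Gamma(1-d)>0$.

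\emph{Step 3: back to small coupling.} Fix such an $h$. The analytic function $\Gamma$ is not identically zero, so $\Gamma(t)>0$ for all small $t>0$. For these $t$, the potential $V+s(t)\chi-tW_h$ satisfies Assumption \ref{a2} with the same index sets. Its coefficient $\Gamma_m$ is a positive multiple of $\Gamma(t)$. The perturbation tends to zero in $C_c^\infty$ as $t\to0$. Together with Lemma \ref{spec}, this proves (i).
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{sEx}

We work in the space $\mathcal X$ of odd $H^1$ functions which are even in $x_3$. It is preserved by the flow. In $\mathcal X$ the operator $H$ has one eigenvalue $e$, with orthonormal eigenfunctions $\phi_\pm=(x_1\pm ix_2)f$. Let $\vartheta$ be the angle about the $x_3$ axis. For $z=(z_+,z_-)$, put
\[
z\cdot\phi=z_+\phi_++z_-\phi_-,\qquad\ell=|z_+|^2-|z_-|^2,\qquad c_0=\|\phi_+\|_4^4 .
\]
Integration in $\vartheta$ gives $\|z\cdot\phi\|_4^4=c_0(3|z|^4-\ell^2)/2$. Since $A=0$, the endpoint Strichartz estimates hold for $e^{-itH}P_c$, with solutions in $L^2_tL^6$ and sources in $L^2_tL^{6/5}$ \cite{JSS,KeT}.

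\emph{Step 1: the profile.} Among functions in $\mathcal X$ which are even in $x_2$, the eigenvalue $e$ is simple, with eigenfunction $\phi_0=\sqrt2\,x_1f$. The proof of Lemma \ref{profile} with $N=1$, carried out in this class, gives standing waves $Q[\rho]$. They satisfy $(\phi_0,Q[\rho])=\rho$ and have frequency $E(\rho^2)=e-\frac32c_0\rho^2+O(\rho^4)$.

By the implicit function theorem, define $\Phi=z\cdot\phi+q(z)$, where $q=O(|z|^3)$ lies in $\Sigma\cap\mathcal X\cap\Ran P_c$ and solves
\[
(H-E(|z|^2))q+P_cg(\Phi)=0 .
\]
By uniqueness, $\Phi$ commutes with phase changes, rotations in $\vartheta$ and the reflection in $x_2$. When $\ell=0$, it is a rotation of the real function $Q[|z|]$, times a phase. We have
\[
\EE'(\Phi)=E\Phi+r\cdot\phi,\qquad r_\pm=\pm\tfrac12c_0\ell z_\pm+O(|z|^5),
\]
and $r$ vanishes when $\ell=0$. So does the angular momentum $J(z)=\la\Phi,-i\pp_\vartheta\Phi\ra=\ell+O(|z|^6)$.

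The remainders here are smooth. In the region $|z_\pm|\sim\ee$, the distance to $\{\ell=0\}$ is $O(|\ell|/\ee)$. The mean value theorem and \eqref{YS} therefore give
\begin{equation}\label{YSJ}
\begin{gathered}
J=\ell(1+O(\ee^4)),\qquad\|S\|_\Sigma\lesssim\ee^3|J|,\\
Y_\pm=-i\big(E\pm\tfrac12c_0J\big)z_\pm+O(\ee^3|J|).
\end{gathered}
\end{equation}

\emph{Step 2: the reduced equations.} Fix a small $\ee$. Let $\OO$ be the nonempty open set of $\psi_0\in\mathcal X$ with
\[
\big|\|\psi_0\|_2-\ee\big|<\ee^3,\qquad\|P_c\psi_0\|_{H^1}<\ee^3,\qquad\big||(\phi_+,\psi_0)|^2-|(\phi_-,\psi_0)|^2\big|<\ee^3 .
\]
The conserved quantity $2\EE-e\|\psi\|_2^2+\frac34c_0\|\psi\|_2^4$ equals
\[
\la(H-e)P_c\psi,P_c\psi\ra+\tfrac14c_0\big(|(\phi_+,\psi)|^2-|(\phi_-,\psi)|^2\big)^2+O(\ee^3\|P_c\psi\|_{H^1}).
\]
It is $O(\ee^6)$ on $\OO$. So the decomposition of Lemma \ref{modul} satisfies, for all $t$,
\begin{equation}\label{orb}
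|z|=\ee+O(\ee^3),\qquad|\ell|+\|\eta\|_{H^1}\lesssim\ee^3 .
\end{equation}

Let $\theta(t)$ be a continuous argument of $z_+\bar z_-$. From now on let $w=\|\eta\|_6$. By \eqref{YSJ} and \eqref{small},
\begin{equation}\label{th}
\dot\theta=-c_0J+O(\ee^2|J|+\ee w).
\end{equation}
Rotation invariance of $\EE$ gives $\dot J=2\la iD\Phi(\dot z-Y),\pp_\vartheta\Phi\ra$. Take $v=(iz_+,-iz_-)$ in \eqref{mod}. Then $D\Phi\,v=\pp_\vartheta\Phi$ and $DS\,v=\pp_\vartheta S$, so
\begin{equation}\label{J}
\dot J=2\la F_2,\pp_\vartheta\Phi\ra+O(\ee^4w^2+\ee^3|J|w).
\end{equation}
In particular $|\dot J|\lesssim\ee^2w^2+\ee^3|J|w$.

If \eqref{select} holds, then $e^{-i\gamma(t)}\psi(t)\rightharpoonup Q$. By weak continuity $z_+\bar z_-$ converges, and hence so does $\theta$. Thus $\psi_0$ belongs to one of the relatively closed sets
\[
\OO_T=\{\psi_0\in\OO:|\theta(t)-\theta(T)|\le\ee\text{ for all }t\ge T\},\qquad T\in\mathbb N .
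\]
By Baire's theorem, it suffices to show that each $\OO_T$ has empty interior.

\emph{Step 3: an identity on $\OO_T$.} Let $\psi_0\in\OO_T$ and $T\le T_1<T_2$. Put $\eta_1(t)=e^{-i(t-T_1)H}\xi(T_1)$. Write $\|\cdot\|$ for the norm of $L^2(T_1,T_2)$ or of $L^2(T_1,T_2;L^6)$. Since $\|F\|_{6/5}\lesssim\ee^2w$, the endpoint estimate gives
\begin{equation}\label{e1}
\|\eta-\eta_1\|\lesssim\ee^3\|J\|+\ee^2\|w\| .
\end{equation}
Integrating the derivative of $(\theta-\theta(T))J$, and using \eqref{th} and \eqref{J}, gives
\begin{equation}\label{e2}
\|J\|^2\lesssim\ee\big(|J(T_1)|+|J(T_2)|\big)+\ee^2\|w\|^2 .
\end{equation}
Both $J$ and $\|\eta_1\|$ are bounded independently of $T_2$. Hence $J,w\in L^2(T,\infty)$. It follows that $\dot J\in L^1(T,\infty)$ and $J(t)\to0$.

Now take $T_2=\infty$. By \eqref{J}, $|J(T_1)|\lesssim\ee^2\|w\|^2+\ee^4\|J\|^2$. So \eqref{e2} gives $\|J\|\lesssim\ee\|w\|$, and \eqref{e1} gives $\|\eta-\eta_1\|\lesssim\ee^2\|\eta_1\|$. In particular $\|\eta_1\|\sim\|w\|\to0$ as $T_1\to\infty$. Integrating \eqref{J}, we find
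\begin{equation}\label{torque}
-J(T_1)=2\int_{T_1}^\infty\la F_2(\Phi,\eta_1),\pp_\vartheta\Phi\ra\,dt+O(\ee^4\|\eta_1\|^2),
\end{equation}
where $F_2(\Phi,\eta_1)$ is $F_2$ with $\eta_1$ in place of $\eta$.

\emph{Step 4: an incoming wave.} Suppose that $\psi_0$ is an interior point of $\OO_T$. After a rotation, we may assume $\theta(T)=0$. Fix a nonzero function $u_0=(x_1+x_2)h_0(|x|)\in H^1\cap\Ran P_c$, independent of $\ee$. Then $u(t)=e^{-itH}u_0$ has the form $(x_1+x_2)h(t,|x|)$, and
\[
c_1=\int_\RR\int_{\RR^3}x_1^2x_2^2f^2|h|^2\,dx\,dt>0 .
\]
For every $\gamma\in\RR$, a direct computation gives
\begin{equation}\label{sign}
\begin{aligned}
\la F_2(\ee e^{i\gamma}\phi_0,u),\ee e^{i\gamma}\pp_\vartheta\phi_0\ra
&=4\ee^2\int x_1^2x_2^2f^2\big(2|h|^2+\Re(e^{2i\gamma}\bar h^2)\big)\\
&\ge4\ee^2\int x_1^2x_2^2f^2|h|^2 .
\end{aligned}
\end{equation}

For a small fixed $\delta>0$, the data $\psi_0+\delta u(-k)$ belong to $\OO_T$ for all $k\in\mathbb N$. Let $\psi^k$ be the corresponding solutions. Fix $T_1\ge T$ and let $k\to\infty$. Then $u(t-k)\to0$ in $L^2(0,T_1;L^6)$. We also have
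\[
\|g(\psi^k)-g(\psi)\|_{6/5}\lesssim\ee^2\|\psi^k-\psi\|_6 .
\]
Strichartz estimates on successive unit intervals therefore give
\[
\psi^k(t)-\psi(t)-\delta u(t-k)\to0\quad\text{in }C([0,T_1];L^2).
\]
By weak continuity, $z^k(T)\to z(T)$ and $z^k(T_1)\to z(T_1)$. Hence
\[
\eta_1^k=\eta_1+\delta u(\cdot-k)+o(1)\quad\text{in }L^2(T_1,\infty;L^6).
\]
Moreover, for large $k$ we have $|\theta^k(t)|\le2\ee$ for all $t\ge T$. By \eqref{orb}, this gives $\Phi(z^k(t))=\ee e^{i\gamma_k(t)}\phi_0+O(\ee^2)$ in $\Sigma$, for some phase $\gamma_k(t)$.

Apply \eqref{torque} to $\psi^k$, use \eqref{sign}, and let $k\to\infty$. We obtain
\[
-J(T_1)\ge8c_1\ee^2\delta^2-C\ee^3\delta^2-C\ee^2\|\eta_1\|(\delta+\|\eta_1\|).
\]
Letting $T_1\to\infty$ gives $8c_1\le C\ee$, which is false for small $\ee$. So \eqref{select} fails for all data in $\OO$ outside a meagre subset of $\mathcal X$. \qed

\appendix

\section{Nonlinear bound states}

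\begin{proof}[Proof of Lemma \ref{profile}]
For arbitrary $\Phi_n\in\Sigma$, $n\in\NN$, we have $g(\sum z^n\Phi_n)=\sum_{n\in\II}z^ng_n$, where
\[
g_n=\sigma\sum_{n'-n''+n'''=n}s^{(|n'|+|n''|+|n'''|-|n|)/2}\,\Phi_{n'}\overline{\Phi_{n''}}\Phi_{n'''} .
\]
This is a polynomial in $s$ with values in $\Sigma$. The eigenfunctions are complex, so we introduce extra unknowns $\beta\in\RR^N$ besides $\omega\in\RR^N$. We solve
\[
(H-n\cdot\omega)\Phi_n+g_n=\begin{cases}i\beta_j\phi_j,&n=\delta_j,\\0,&n\in\NN,\ \|n\|\ge3,\end{cases}\qquad(\phi_j,\Phi_{\delta_j})=1 .
\]

At $s=0$ we have $g_{\delta_j}=0$, and the other $g_n$ involve only indices $n'\prec n$. So $(\Phi_n,\omega,\beta)=(\phi_n,e,0)$ is a solution, and the linearized system is triangular. Its diagonal blocks are the operators $H-n\cdot e$ for $\|n\|\ge3$, and the maps
\[
(\Sigma\cap\phi_j^\perp)\times\CC\ni(q,\mu)\mapsto(H-e_j)q-\mu\phi_j .
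\]
By Assumption \ref{a2}, all of them are isomorphisms onto $e^{-a\la x\ra}L^2$. The implicit function theorem gives a smooth solution for small $s$.

It remains to remove $\beta$. Write $z_j=|z_j|e^{i\vartheta_j}$. The average over the torus of $\frac\sigma4\pp_{\vartheta_j}\|\Phi\|_4^4=\la\pp_{\vartheta_j}\Phi,g(\Phi)\ra$ is zero. That is,
\[
\sum_{n\in\NN}n_j|z^n|^2\Im(\Phi_n,g_n)=0 .
\]
By the equations, $\Im(\Phi_n,g_n)$ equals $\beta_k$ if $n=\delta_k$, and vanishes otherwise. Hence $\beta_jz_j=0$. Since $iD\Phi\,Y_0=\sum(n\cdot\omega)z^n\Phi_n$, this proves \eqref{S0}. Comparison with \eqref{rec} gives $g_m(0)=G_m$. On the $j$th coordinate axis, $z^n$ vanishes for every $n\in\II$ except $\delta_j$, so $S_0=0$ there.
\end{proof}

\section{Proof of Lemma \ref{equiv}}

Let $E^1$ have the norm $\|f\|_E+\|\nabla f\|_E$. The operator $L=H+\Delta$ is bounded from $E^1$ to $E$. For $\mu\ge1$, the kernel of $r_\mu=(\mu-\Delta)^{-1}$ shows that $r_\mu$ is $O(\mu^{-1})$ on $E$ and on $E^1$, and $O(\mu^{-1/2})$ from $E$ to $E^1$. For large $\mu$, the operator $(H+\mu)^{-1}=r_\mu(1+Lr_\mu)^{-1}$ is then $O(\mu^{-1})$ on $E$ and $O(\mu^{-1/2})$ from $E$ to $E^1$. Hence
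\[
d_\mu=(H+\mu)^{-1}-r_\mu=-(H+\mu)^{-1}Lr_\mu
\]
is $O(\mu^{-1})$ from $E$ to $E^1$, and $O(\mu^{-2})$ from $E^1$ to $E$. It follows that
\[
(H+K)^{\mp1/2}-(K-\Delta)^{\mp1/2}=\pm\frac1\pi\int_0^\infty\tau^{\mp1/2}d_{K+\tau}\,d\tau
\]
is bounded from $E$ to $E^1$ for the upper sign, and from $E^1$ to $E$ for the lower sign. The multipliers $(K-\Delta)^{\mp1/2}$ have the same mapping properties, which proves the lemma. \qed

\section{Proof of Lemma \ref{indep}}

The proof is a lower bound on decay in the spirit of Froese and Herbst \cite{FH}. Suppose that $\sum\mu_k|\phi_k|^2=0$, and let $j$ be the largest index with $\mu_j\ne0$. Then $|\phi_j|\lesssim\sum_{k<j}|\phi_k|$. Agmon's upper bound gives $e^{\alpha|x|}\phi_k\in L^2$ for all $\alpha<\sqrt{-e_k}$. So there are $\alpha_1>\alpha_0>\kappa:=\sqrt{-e_j}$ with $e^{\alpha_1|x|}\phi_j\in L^2$. We show that this forces $\phi_j=0$.

We first change gauge to make the divergence decay. Let $\chi=(1-\Delta)^{-1}\nabla\cdot A$. Then $\chi=O(\la x\ra^{-1-b})$ and $\Delta\chi$ is bounded. The interior gradient estimate gives $\nabla\chi=O(\la x\ra^{-(1+b)/2})$, and we have $\nabla\cdot(A+\nabla\chi)=\chi$. With $r=|x|$, the function $u=e^{i\chi}\phi_j$ thus satisfies
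\begin{equation}\label{ineq}
|(-\Delta+\kappa^2)u|\le o(r^{-1/2})(|u|+|\nabla u|).
\end{equation}

Let $\alpha\ge\alpha_0$ be such that $e^{\alpha'r}u\in L^2$ for some $\alpha'>\alpha$. By elliptic regularity, the same holds for two derivatives of $u$. For $\tau>0$ put $F=\alpha r+\gamma r/(1+\tau r)$, so that $\alpha\le F'\le\alpha+\gamma$ and $|rF''|\le\gamma$. Let $\tilde u$ be $u$ cut off smoothly to $r>R$, with $\tilde u=u$ for $r>R+1$.

Regard $v=re^F\tilde u$ as a function of $r$ with values in $L^2(S^2)$, and let $\Omega=(-\Delta_{S^2})^{1/2}$. Then
\[
f:=re^F(-\Delta+\kappa^2)\tilde u=-v''+2F'v'+(r^{-2}\Omega^2+\kappa^2-F'^2+F'')v .
\]
Pairing with $2rv'$ and integrating gives
\begin{multline*}
\int\Big[(1+4rF')\|v'\|^2+r^{-2}\|\Omega v\|^2+(F'^2-\kappa^2+2rF'F'')\|v\|^2\\
+2rF''\la v,v'\ra\Big]dr=2\int r\la f,v'\ra\,dr .
\end{multline*}
Choose $\gamma>0$ small, depending only on $\alpha_0$ and $\kappa$. By Cauchy--Schwarz,
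\[
\int\big(\alpha r\|v'\|^2+r^{-2}\|\Omega v\|^2+\alpha^2\|v\|^2\big)dr\lesssim\alpha^{-1}\int r\|f\|^2dr,
\]
uniformly in $\alpha$ and $\tau$. By \eqref{ineq}, the right side is absorbed by the left for a large $R$ independent of $\alpha$ and $\tau$, except for the cutoff terms supported in $R\le r\le R+1$. Letting $\tau\to0$, we obtain
\[
\|e^{(\alpha+\gamma)r}\tilde u\|_2\le Ce^{(\alpha+\gamma)(R+1)},
\]
with $C$ independent of $\alpha$.

Each application improves the decay rate by the fixed amount $\gamma$. So this bound holds for all $\alpha\ge\alpha_0$. Letting $\alpha\to\infty$ shows that $u=0$ for $r>R+1$. Unique continuation then gives $\phi_j=0$, a contradiction. \qed

\end{document}
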